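\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Lw}{\mathcal{L}_\omega}
\newcommand{\Hp}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}

\title{A sharp uniqueness criterion for very weak solutions\\ of the $p$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the uniqueness of very weak solutions to quasilinear elliptic problems modelled on
\[
\dv(|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
where $\Omega\subset\R^n$ is bounded, $n\ge2$ and $p\neq2$. Solutions are known to exist for $F\in L^q$ when $q<p$ is close to $p$. Their uniqueness has been an open question since the work of Iwaniec, Sbordone and Lewis. We show that it fails for every $q<p$, and we find the exact threshold. If $\omega$ is nonincreasing and $\Omega$ has a uniformly $p$-thick complement, the problem is uniquely solvable for all $F\in\bigcap_{q<p}L^q$ with $|F|^p\omega(|F|)\in L^1$ if and only if
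\[
\int_1^\infty\omega(t)^{\frac{|p-2|}{2p}}\,\frac{dt}{t}=\infty .
\]
In the scale $L^p\log^{-\theta}L$ this means $\theta\le 2p/|p-2|$, which doubles the previously known range. Sufficiency follows from a good-$\lambda$ type inequality for the difference of two solutions, and necessity from a staircase construction.
\end{abstract}

\section{Introduction}

In this paper we determine how far below the energy space $L^p$ the datum $F$ may lie before the Dirichlet problem
\begin{equation}\label{eq:pLap}
\dv(|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
loses uniqueness. Throughout, $\Omega\subset\R^n$ is a nonempty bounded open set, $n\ge2$, and
\[
1<p<\infty,\qquad p\ne2,\qquad m:=\frac{2p}{|p-2|},\qquad A_p(\xi):=|\xi|^{p-2}\xi .
\]
The counterexamples are built for \eqref{eq:pLap} itself. The positive results hold for the more general problem
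\begin{equation}\label{eq:main}
\dv\A(x,\nabla u)=\dv A_p(F)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
Here $\A:\Omega\times\R^n\to\R^n$ is a Carath\'eodory map with $\A(x,0)=0$. We assume that, for some $\Lambda\ge1$, almost every $x$ and all $\xi\ne\eta$,
\begin{align}
|\A(x,\xi)-\A(x,\eta)|&\le\Lambda(|\xi|+|\eta|)^{p-2}|\xi-\eta|,\label{A1}\\
(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta)&\ge\Lambda^{-1}\Phi(\xi,\eta),\label{A2}
\end{align}
where $\Phi(\xi,\eta)=\max\{|\xi|,|\eta|\}^{p-2}|\xi-\eta|^2$ and $\Phi(0,0)=0$.

\medskip
1.1. \textbf{Relation to prior works.}
For $F\in L^p$, monotonicity gives exactly one solution in $W^{1,p}_0(\Omega)$, called the energy solution. The $L^q$ theory for $q>p$ began with Iwaniec \cite{Iw83}. Exponents below $p$ were reached by Iwaniec \cite{Iw92}, Iwaniec and Sbordone \cite{IS}, and Lewis \cite{Le93}. For $q<p$ close to $p$ and reasonable domains, one has the estimate $\|\nabla u\|_{L^q}\le C\|F\|_{L^q}$ and the existence of a solution in $W_0^{1,q}(\Omega)$. We refer to \cite{IS}, to Adimurthi and Phuc \cite{AP}, and to Bul\'\i\v cek and Schwarzacher \cite{BS}. These works leave open whether the solution is unique. When $p=2$ it is, because the difference of two solutions solves a uniformly elliptic linear equation; see \cite{BDS} for more on operators of linear growth.

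For $p\neq2$, uniqueness has been proved only in spaces logarithmically close to $L^p$. Greco, Iwaniec and Sbordone \cite{GIS} obtained it in grand Sobolev spaces. Farroni, Greco and Moscariello \cite{FGM1,FGM2} treated the Zygmund spaces $L^p\log^{-\theta}L$ with $0<\theta\le p/|p-2|$, which is the largest range known to us.

The known negative results concern other regimes. Colombo and Tione \cite{CT} disproved a conjecture of \cite{IS} by constructing planar solutions of the homogeneous equation that have infinite energy and lie in $W^{1,q}$ for some $q>\max\{1,p-1\}$. Schikorra \cite{Sc} showed that the a priori estimate also fails for small $q$; see \cite{SV} for recent results on equations of linear growth. Examples of this kind cannot exist for $q$ close to $p$, where the a priori estimate is true and homogeneous solutions have finite energy. Above the energy exponent, D'Onofrio and Iwaniec \cite{DI} studied the continuity of the solution map and found nonuniqueness in the whole space. To our knowledge, the question on bounded domains with $q$ slightly below $p$ has remained unanswered.

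We follow Nguyen and Tran \cite{NT} in working on domains with $p$-thick complement, and our argument resembles the level-set scheme that they use for gradient estimates. One splits the domain along the level sets of a maximal function of the gradient, compares with a more regular function, integrates over the levels, and absorbs a small term. We apply such a scheme to the \emph{difference} of two solutions. As the energy is infinite, the comparison function is the Lipschitz truncation of Acerbi and Fusco \cite{AF}, used as in \cite{Le93,AP}. Two further steps give the sharp result. Both the gradient difference and the flux difference are estimated through $\Phi$. The levels are then weighted by a cut-off function of $\log\lambda$ adapted to the data, in place of a power of $\lambda$.

The counterexamples use the staircase laminates of Faraco \cite{Fa} and of Astala, Faraco and Sz\'ekelyhidi \cite{AFS}, which are also the tool of \cite{CT}. Error sets are treated by restarting the construction, as in \cite{KMSX}. What we add is that the datum is free. One of the two solutions can therefore be used to give the equation for their difference an arbitrarily large ellipticity ratio.

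\medskip
1.2. \textbf{Notation and definitions.}
\begin{itemize}
\item The letters $C,c$ denote positive constants that may change from line to line. We write $|U|$ for Lebesgue measure and $q_*=\max\{1,p-1\}$.
\item Functions on $\Omega$ are extended by zero. The operator $\mathbf M$ is the uncentered Hardy--Littlewood maximal operator over open balls of $\R^n$.
\item We use freely that $F\mapsto A_p(F)$ is a homeomorphism from $L^q$ onto $L^{q/(p-1)}$ for $q>q_*$, and is uniformly continuous on bounded sets.
\end{itemize}

\begin{definition}[Very weak solution]
Let $q>q_*$ and $F\in L^q(\Omega;\R^n)$. A function $u\in W^{1,q}_0(\Omega)$ is a very weak solution of \eqref{eq:main} if
\[
\int_\Omega\A(x,\nabla u)\cdot\nabla\varphi\,dx=\int_\Omega A_p(F)\cdot\nabla\varphi\,dx\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
\end{definition}

\begin{definition}[Uniformly $p$-thick complement]
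The complement of $\Omega$ is uniformly $p$-thick if there is $c_0>0$ such that, for all $x\notin\Omega$ and $\varrho>0$, the variational $p$-capacity satisfies
\begin{equation}\tag{P}\label{P}
\mathrm{cap}_p\big(\overline B_\varrho(x)\setminus\Omega,B_{2\varrho}(x)\big)\ge c_0\,\mathrm{cap}_p\big(\overline B_\varrho(x),B_{2\varrho}(x)\big).
\end{equation}
\end{definition}

Condition \eqref{P} holds for Lipschitz domains, and for every $\Omega$ when $p>n$. It enters only through the next result, which rests on the self-improvement theorem of Lewis \cite{Le88}.

\begin{lemma}[Pointwise Hardy inequality, see \cite{Ha,KM}]\label{lem:Hardy}
Under \eqref{P} there are $r\in(1,p)$ and $C$, depending only on $n,p,c_0$, such that every $w\in C_c^\infty(\Omega)$ satisfies
\[
|w(x)|\le C\,\mathrm{dist}(x,\partial\Omega)\,\mathbf M(|\nabla w|^r)(x)^{1/r}\qquad\text{for }x\in\Omega .
\]
\end{lemma}

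By H\"older's inequality we may increase $r$, and we fix it in $(q_*,p)$. By density, the inequality holds almost everywhere for $w\in W^{1,q}_0(\Omega)$ with $q>r$. We write
\[
T_h:=\mathbf M(|h|^r)^{1/r}.
\]

\begin{definition}[The classes $\Lw$]
Let $\omega:[0,\infty)\to(0,1]$ be nonincreasing. The class $\Lw$ consists of the vector fields $h$ on $\Omega$ such that
\[
\int_\Omega|h|^p\omega(|h|)\,dx<\infty\qquad\text{and}\qquad\int_\Omega|h|^q\,dx<\infty\ \text{ for all }0<q<p .
\]
A subset of $\Lw$ is bounded if each of these integrals is bounded on it.
\end{definition}

No further regularity of $\omega$ is assumed. The decisive condition is of Osgood type:
\begin{equation}\tag{O}\label{O}
\int_1^\infty\omega(t)^{1/m}\,\frac{dt}{t}=\infty .
\end{equation}

1.3. \textbf{Statement of the main results.}
Whenever \eqref{P} is assumed, $q_0\in(r,p)$ denotes the exponent fixed in Section~\ref{sec:level}. It depends only on $n,p,\Lambda,c_0$.

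\begin{theorem}[Good-$\lambda$ theorem for differences]\label{th:good}
Assume \eqref{P} and \eqref{O}, and let $\mathcal B$ be a bounded subset of $\Lw$. There is a constant $C$, and for each $\lambda\ge3$ a constant $C_\lambda$, with the following property. Let $u,v\in W^{1,q_0}(\Omega)$ satisfy $u-v\in W^{1,q_0}_0(\Omega)$ and $\nabla u,\nabla v\in\mathcal B$. If
\[
\dv\big(\A(x,\nabla u)-\A(x,\nabla v)\big)=\dv D\quad\text{in }\Omega
\]
with $D\in L^{q_0/(p-1)}(\Omega;\R^n)$, then
\begin{equation}\label{eq:good}
\int_{\{T_{\nabla u-\nabla v}\le\lambda\}}\Phi(\nabla u,\nabla v)\,dx\le\frac{C}{\log\lambda}+C_\lambda\|D\|_{L^{q_0/(p-1)}} .
\end{equation}
\end{theorem}

\begin{theorem}[Well-posedness under \eqref{O}]\label{th:unique}
Assume \eqref{P} and \eqref{O}.
\begin{enumerate}
\item[(i)] If $u,v\in W^{1,q_0}(\Omega)$, $u-v\in W_0^{1,q_0}(\Omega)$, $\nabla u,\nabla v\in\Lw$ and $\dv\A(x,\nabla u)=\dv\A(x,\nabla v)$, then $u=v$.
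\item[(ii)] For each $F\in\Lw$, problem \eqref{eq:main} has exactly one very weak solution $u\in W^{1,q_0}_0(\Omega)$.
\item[(iii)] If $F_k$ is bounded in $\Lw$ and converges in $L^{q_0}$ to $F\in\Lw$, then the corresponding solutions satisfy $\nabla u_k\to\nabla u$ in $L^q$ for every $q<p$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Nonuniqueness without \eqref{O}]\label{th:non}
Suppose that \eqref{O} fails. For every $\Omega$ there is $F\in\Lw$ for which \eqref{eq:pLap} has a continuum of very weak solutions. All of them are continuous on $\overline\Omega$, belong to $W^{1,q}_0(\Omega)$ for every $q\in[1,p)$, and have their gradient in $\Lw$.
\end{theorem}

\begin{corollary}[Zygmund and grand Lebesgue data]\label{cor}
Assume \eqref{P} and let $\theta>0$. Let $Z$ be either of the spaces defined by
\[
\int_\Omega\frac{|F|^p}{\log^\theta(e+|F|)}\,dx<\infty\qquad\text{or}\qquad\sup_{0<\varepsilon<p-1}\varepsilon^\theta\int_\Omega|F|^{p-\varepsilon}dx<\infty .
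\]
Then \eqref{eq:pLap} has exactly one solution in $W_0^{1,q_0}(\Omega)$ for every $F\in Z$ if and only if $\theta\le 2p/|p-2|$.
\end{corollary}

The last theorem describes the Lebesgue scale. For $F\in L^p$ we denote by $\Hp F$ the energy solution of \eqref{eq:pLap}.

\begin{theorem}[Lebesgue data]\label{th:Leb}
Let $q_*<q<\infty$.
\begin{enumerate}
\item[(i)] If $q<p$, then for a dense set of $F\in L^q(\Omega;\R^n)$ problem \eqref{eq:pLap} has a continuum of solutions in $W^{1,q}_0(\Omega)$. Each of these is the $W^{1,q}$ limit of $\Hp F_k$ for some sequence $F_k\in L^p$ that converges to $F$ in $L^q$.
\item[(ii)] If \eqref{P} holds and $q_0<q<p$, then for all $F$ in a dense $G_\delta$ subset of $L^q(\Omega;\R^n)$ problem \eqref{eq:main} has exactly one solution in $W^{1,q_0}_0(\Omega)$.
\item[(iii)] The map $F\mapsto\nabla\Hp F$ is uniformly continuous, for the $L^q$ distance, on the set $\{F\in L^p\cap L^q:\|F\|_{L^q}\le1\}$ if and only if $q=p$.
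\end{enumerate}
\end{theorem}

Thus, for $q$ slightly below $p$, the data with several solutions form a dense but meagre set. Admitting only limits of energy solutions does not restore uniqueness. Part (iii) shows that the Calder\'on--Zygmund estimates for $q>p$ have no counterpart for differences of solutions, even on a ball. We also note that Theorem~\ref{th:unique}(i) allows arbitrary boundary values and right-hand sides, including the mixed data of \cite{NT}.

\medskip
1.4. \textbf{Paper overview.}
Section~\ref{sec:comp} contains the comparison estimates, and Section~\ref{sec:level} the inequalities obtained by integrating over level sets. The counterexamples are prepared in Section~\ref{sec:stair}, which is independent of the preceding two sections. The main theorems are proved in Section~\ref{sec:proofs}.

\section{Comparison estimates}\label{sec:comp}

For a pair of functions $u,v$ we use the abbreviations
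\[
E=\nabla u-\nabla v,\quad \sigma=\A(x,\nabla u)-\A(x,\nabla v),\quad H=\max\{|\nabla u|,|\nabla v|\},\quad \Phi=H^{p-2}|E|^2 .
\]

\subsection{Pointwise estimates}

\begin{lemma}\label{lem:point}
One has $|\sigma|\le CH^{p-1}$ and $H^p\le C(\Phi+|\nabla v|^p)$. Moreover,
\begin{align}
|E|^p&\le C\Phi, & |\sigma|&\le C\Phi^{1/2}H^{p/m} &&\text{if }p>2,\label{p>2}\\
|\sigma|^{p'}&\le C\Phi, & |E|&=\Phi^{1/2}H^{p/m} &&\text{if }p<2.\label{p<2}
\end{align}
If, along a sequence of pairs, $H$ is bounded in $L^q(\Omega)$ and $\Phi\to0$ in measure, then $E\to0$ in $L^s(\Omega)$ for every $s<q$.
\end{lemma}

\begin{proof}
We have $|E|\le2H$, $|\sigma|\le CH^{p-2}|E|$ and $p/m=|p-2|/2$. These give the first bound, \eqref{p>2}, and the identity in \eqref{p<2}. If $p<2$, then $p'>2$ and
\[
|\sigma|^{p'}\le CH^{(p-2)p'+p'-2}|E|^2=C\Phi .
\]
If $|\nabla u|\ge2|\nabla v|$, then $\Phi\ge H^p/4$; otherwise $H\le2|\nabla v|$. This proves the second bound. In the last statement, \eqref{p>2} and \eqref{p<2} give $E\to0$ in measure, and Vitali's convergence theorem applies.
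\end{proof}

\subsection{Comparison with Lipschitz functions}

In the rest of this section and in Section~\ref{sec:level} we assume \eqref{P}.

\begin{lemma}\label{lem:comp}
Let $q>r$ and $u,v\in W^{1,q}(\Omega)$, with $u-v\in W^{1,q}_0(\Omega)$ and $\dv\sigma=\dv D$ for some $D\in L^1(\Omega;\R^n)$. Let $T=T_h$, where $0\ne h\in L^q(\Omega)$ and $|h|\ge|E|$. Then, for every $\lambda>0$,
\begin{equation}\label{eq:level}
\int_{\{T\le\lambda\}}\Phi\,dx\le C\lambda\int_{\{T>\lambda\}}|\sigma|\,dx+C\int_\Omega|D|\min\{T,\lambda\}\,dx .
\end{equation}
If $\psi$ is bounded, nonincreasing and locally Lipschitz on $(0,\infty)$, and tends to zero at infinity, then
\begin{equation}\label{eq:int}
\int_\Omega\Phi\,\psi(T)\,dx\le C\int_\Omega|\sigma|\int_0^{T}\lambda|\psi'(\lambda)|\,d\lambda\,dx+C\int_\Omega|D|\int_0^{T}\psi(\lambda)\,d\lambda\,dx .
\end{equation}
The constant $C$ depends only on $n,p,\Lambda,c_0$.
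\end{lemma}

\begin{proof}
Put $w=u-v$. For $x,y$ outside a null set we have the standard inequality
\[
|w(x)-w(y)|\le C|x-y|\,(T(x)+T(y)),
\]
and Lemma~\ref{lem:Hardy} gives $|w(x)|\le C\,T(x)\,\mathrm{dist}(x,\partial\Omega)$. After removing this null set from $\Omega$, the function equal to $w$ on $\Omega\cap\{T\le\lambda\}$ and to $0$ on $\R^n\setminus\Omega$ is therefore $C\lambda$-Lipschitz. Let $w_\lambda$ be an extension to $\R^n$ with the same Lipschitz constant. Then $\nabla w_\lambda=E$ almost everywhere on $\{T\le\lambda\}$. Since $|E|\le T$, it follows that $|\nabla w_\lambda|\le C\min\{T,\lambda\}$.

Mollifying $(|w_\lambda|-\varepsilon)_+\,\mathrm{sign}\,w_\lambda$ yields functions in $C_c^\infty(\Omega)$ whose gradients converge boundedly and almost everywhere to $\nabla w_\lambda$. As $\sigma,D\in L^1$, we obtain
\[
\int_\Omega\sigma\cdot\nabla w_\lambda\,dx=\int_\Omega D\cdot\nabla w_\lambda\,dx,
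\]
and \eqref{A2} gives \eqref{eq:level}. To get \eqref{eq:int}, multiply \eqref{eq:level} by $-\psi'(\lambda)$, integrate over $\lambda>0$ and use Tonelli's theorem.
\end{proof}

\section{Level-set inequalities}\label{sec:level}

Let $0<\beta\le(p-r)/2$ and $q_0=p-\beta$. Since $r>p-1$, we have $\beta<1/2$. The proofs of Lemmas~\ref{lem:global} and~\ref{lem:energy} each require $C\beta\le1/2$ for a constant $C=C(n,p,\Lambda,c_0)$. We fix $\beta$ so that both requirements hold.

\begin{lemma}\label{lem:max}
Let $0\neq h\in L^{q_0}(\Omega)$ and $T=T_h$. Let $\rho\ge0$ be such that $t^\beta\rho(t)$ is nondecreasing, left continuous and bounded on $(0,\infty)$. Then
\[
\int_{\R^n}T^p\rho(T)\,dx\le C(n,p,r)\int_\Omega|h|^p\rho(T)\,dx<\infty .
\]
\end{lemma}

\begin{proof}
Both integrals are finite, because $|h|\le T\in L^{q_0}(\R^n)$. A ball on which the mean of $|h|^r$ exceeds $t^r$ is contained in $\{T>t\}$. The Vitali covering lemma therefore gives $t^r|\{T>t\}|\le3^n\int_{\{T>t\}}|h|^r$. Hence, for $\lambda\ge0$,
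\begin{align*}
\int_{\{T>\lambda\}}T^{q_0}dx&=\lambda^{q_0}|\{T>\lambda\}|+q_0\int_\lambda^\infty t^{q_0-1}|\{T>t\}|\,dt\\
&\le\frac{3^nq_0}{q_0-r}\int_{\{T>\lambda\}}|h|^rT^{q_0-r}dx ,
\end{align*}
where the first term on the right of the identity is absent if $\lambda=0$. Each nonempty set $\{T^\beta\rho(T)>\tau\}$ has the form $\{T>\lambda\}$. Integration over $\tau>0$ gives
\[
\int_{\R^n} T^p\rho(T)\,dx\le C\int_\Omega|h|^rT^{p-r}\rho(T)\,dx,
\]
and H\"older's inequality completes the proof.
\end{proof}

We call $\psi:[0,\infty)\to(0,1]$ \emph{admissible} if it is nonincreasing and $t^\beta\psi(t)$ is nondecreasing. Such a function is locally Lipschitz on $(0,\infty)$, with $t|\psi'(t)|\le\beta\psi(t)$. Consequently,
\begin{equation}\label{eq:adm}
\int_0^t\psi(\lambda)\,d\lambda\le2t\psi(t),\qquad\int_0^t\lambda|\psi'(\lambda)|\,d\lambda\le2\beta t\psi(t).
\end{equation}
The next lemma is a version of the a priori estimates of \cite{IS,Le93,AP}.

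\begin{lemma}[Global estimate]\label{lem:global}
Let $u\in W^{1,q_0}_0(\Omega)$ solve \eqref{eq:main} with $F\in L^{q_0}$, and let $\psi$ be admissible. Then
\begin{equation}\label{eq:global}
\int_\Omega|\nabla u|^p\psi(|\nabla u|)\,dx\le C\int_\Omega|F|^p\psi(|F|)\,dx .
\end{equation}
In particular, if $F$ ranges over a bounded subset of $L^q$ with $q_0\le q<p$, so does $\nabla u$. If $F$ ranges over a bounded subset of $\Lw$, then $\nabla u$ ranges over a bounded subset of $\mathcal L_{\hat\omega}$, where $\hat\omega(t)=\omega(t^2)$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\min\{\psi,kt^{-\beta}\}$ and letting $k\to\infty$ at the end, we may assume that $t^\beta\psi$ is bounded. Let $h=|\nabla u|+|F|$, which we may assume to be nonzero. Put $T=T_h$ and $N=\int_{\R^n} T^p\psi(T)\,dx<\infty$. Apply Lemma~\ref{lem:max}, then \eqref{eq:int} with $v=0$ and $D=A_p(F)$, and then \eqref{eq:adm}. This gives
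\[
N\le C\int_\Omega(|\nabla u|^p+|F|^p)\psi(T)\,dx\le C\beta N+C\int_\Omega|F|^{p-1}T\psi(T)\,dx .
\]
Absorbing $C\beta N$ and using H\"older's inequality, we get $N\le C\int_\Omega|F|^p\psi(T)\,dx$. Now $\psi(T)\le\psi(|F|)$ and $t^p\psi(t)$ is nondecreasing, so \eqref{eq:global} follows.

The statement on $L^q$ corresponds to $\psi(t)=\min\{1,t^{q-p}\}$. For the last statement take
\[
\psi(t)=\sup_{0<\tau\le1}\tau^\beta\omega(\tau^2t^2).
\]
This function is nonincreasing, and $t^\beta\psi(t)=\sup_{0<y\le t}y^\beta\omega(y^2)$, so it is admissible. Distinguishing the cases $\tau\ge t^{-1/2}$ and $\tau<t^{-1/2}$, we find $\hat\omega(t)\le\psi(t)\le\omega(t)+t^{-\beta/2}$. The claim now follows from \eqref{eq:global}.
\end{proof}

\begin{lemma}[Stability at energy data]\label{lem:energy}
Let $q_0<q<p$, and let $v$ be the energy solution of \eqref{eq:main} with datum $F\in L^p$. If $F_k\to F$ in $L^q$ and $u_k\in W^{1,q_0}_0(\Omega)$ are any very weak solutions with data $F_k$, then $u_k\to v$ in $W^{1,q_0}_0(\Omega)$.
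\end{lemma}

\begin{proof}
Consider the pair $(u_k,v)$, with $D_k=A_p(F_k)-A_p(F)$ and $T=T_{2H}$. By Lemma~\ref{lem:global}, $H$ and $T$ are bounded in $L^q$ and in $L^{q_0}$. Fix $\lambda>0$, let $\psi(t)=\min\{1,(\lambda/t)^\beta\}$, and put $I=\int_\Omega\Phi\,\psi(T)\,dx<\infty$. Since $\psi'=0$ on $(0,\lambda)$, \eqref{eq:int}, \eqref{eq:adm} and H\"older's inequality give
\[
I\le C\beta\int_{\{T>\lambda\}}T^p\psi(T)\,dx+C_\lambda\|D_k\|_{L^{q_0/(p-1)}} .
\]
We apply Lemma~\ref{lem:max} with $\rho=\psi\mathbf 1_{(\lambda,\infty)}$ and use $H^p\le C(\Phi+|\nabla v|^p)$. This bounds the last integral by $CI+C\int_{\{T>\lambda\}}|\nabla v|^p$. After absorbing $C\beta I$ we have
\[
\int_{\{T\le\lambda\}}\Phi\,dx\le C\int_{\{T>\lambda\}}|\nabla v|^p\,dx+C_\lambda\|D_k\|_{L^{q_0/(p-1)}} .
\]
Here $|\{T>\lambda\}|\le C\lambda^{-q}$ uniformly in $k$. Letting $k\to\infty$ and then $\lambda\to\infty$ shows that $\Phi\to0$ in measure. Lemma~\ref{lem:point} completes the proof.
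\end{proof}

When neither solution has finite energy, the following cut-off function in the variable $s=\log\lambda$ takes the place of the power weight. Its construction is the only use of \eqref{O}.

\begin{lemma}\label{lem:cut}
Assume \eqref{O}, and let $\delta=\beta/m$ and $0<\varepsilon<1$. There is a nonincreasing $C^1$ function $\chi:\R\to(0,1]$ such that:
\begin{enumerate}
\item[(a)] $\chi=1$ on $(-\infty,0]$ and $|\chi'|\le\varepsilon$;
\item[(b)] $e^{\delta s}\chi(s)$ and $e^{\delta s}|\chi'(s)|$ are nondecreasing and bounded;
\item[(c)] $|\chi'(s)|\le\varepsilon\big(\omega(e^{2s})^{1/m}+e^{-\delta s/2}\big)$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{O} there is $S<\infty$ such that $g(\tau)=\varepsilon\,\omega(e^{4\tau})^{1/m}\mathbf 1_{(0,S)}(\tau)$ has integral one. Put $\chi_0(s)=\int_s^\infty g$ and
\[
\chi(s)=\delta\int_{-\infty}^se^{-\delta(s-\tau)}\chi_0(\tau)\,d\tau,\qquad\text{so that}\qquad-\chi'(s)=\delta\int_{-\infty}^se^{-\delta(s-\tau)}g(\tau)\,d\tau .
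\]
Property (a) follows from $0\le g\le\varepsilon\mathbf 1_{(0,S)}$. Property (b) holds because $\chi_0$ and $g$ are nonnegative and vanish beyond $S$. For (c) we may assume $s>0$, and we split the last integral at $\tau=s/2$.
\end{proof}

\section{Staircase constructions}\label{sec:stair}

A \emph{state} is a pair $z=(E,\sigma)\in\R^n\times\R^n$. A \emph{splitting} of $z$ is a representation
\[
z=\tau z_1+(1-\tau)z_2,\qquad 0<\tau<1,\qquad (E_1-E_2)\cdot(\sigma_1-\sigma_2)=0 .
\]
A \emph{laminate} of $z$ is a finite list of states $z_i$, with weights $\tau_i$ of sum one, obtained from $z$ by successive splittings.

A \emph{perturbation} of $z$ on a bounded open set $U$ is a field $\tilde z=(E+\nabla\varphi,\sigma+\zeta)$ on $U$ with the following properties. The function $\varphi$ is Lipschitz on $\R^n$, the field $\zeta$ is bounded and divergence free in $\R^n$, and both vanish outside $U$. On an open subset of $U$ of full measure, $\tilde z$ is locally constant and takes finitely many values.

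The first lemma is standard in convex integration; compare \cite{AFS,KMSX}.

\begin{lemma}\label{lem:lam}
Let $(\tau_i,z_i)$ be a laminate of $z$. There is $M$ such that, for every bounded open $U$ and $0<\varepsilon<1$, there is a perturbation $\tilde z$ of $z$ on $U$ with $|\tilde z|\le M$ and $|\varphi|\le\varepsilon$, and there are disjoint open sets $U_i\subset U$ with
\[
\tilde z=z_i\ \text{ on }U_i,\qquad|U_i|\ge(1-\varepsilon)\tau_i|U| .
\]
Consequently, every function $V\ge0$ of the state satisfies
\begin{equation}\label{eq:lamV}
\int_UV(\tilde z)\,dx\le|U|\Big(\sum_i\tau_iV(z_i)+\varepsilon\sup_{|z'|\le M}V(z')\Big).
\end{equation}
\end{lemma}

\begin{proof}
Consider first a single splitting. Since $n\ge2$, there are a unit vector $b\perp\sigma_1-\sigma_2$ and a number $c\geq0$ with $E_1-E_2=cb$. The antisymmetric matrix $J=(\sigma_1-\sigma_2)\otimes b-b\otimes(\sigma_1-\sigma_2)$ satisfies $Jb=\sigma_1-\sigma_2$. Let $b_1,\dots,b_{n-1}$ be an orthonormal basis of $b^\perp$, and for small $\eta>0$ put
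\[
\pi(x)=\Big(\min\big\{\eta+(1-\tau)b\cdot x,\ \eta-\tau b\cdot x,\ 1-|b_1\cdot x|,\dots,1-|b_{n-1}\cdot x|\big\}\Big)_+ .
\]
The set $\{\pi>0\}$ is a box. Its part where all $|b_l\cdot x|<1-\eta$ has relative measure $(1-\eta)^{n-1}$. On this part, $\nabla\pi$ takes the values $(1-\tau)b$ and $-\tau b$ in the proportions $\tau$ and $1-\tau$.

By Vitali's covering theorem, $U$ is exhausted, up to a null set, by disjoint and arbitrarily small homothetic copies of the box. Let $\pi_U$ be the sum of the corresponding functions $\varrho_k\pi((x-x_k)/\varrho_k)$. Then $\varphi=c\pi_U$ and $\zeta=J\nabla\pi_U$ have the required properties. The bound $M$ does not depend on $U$ or $\varepsilon$, because $|\nabla\pi|\le1$.

For a general laminate, repeat this construction on the open set belonging to the state that is split next. To prove \eqref{eq:lamV}, choose subsets of the $U_i$ of measure exactly $(1-\varepsilon)\tau_i|U|$; the rest of $U$ has measure $\varepsilon|U|$.
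\end{proof}

Put $a=2(p-1)^{1/(p-2)}$, and note that $a>2$. We call a state \emph{realizable with radius $R$} if
\[
\sigma=R^{p-2}E\qquad\text{and}\qquad0<|E|\le R/a .
\]
The next lemma converts such a linear relation into a difference of two $p$-Laplace fluxes. Its last step is the classical pyramid construction for scalar differential inclusions \cite{Ce,Fr}.

\begin{lemma}\label{lem:real}
Let $(E,\sigma)$ be realizable with radius $R$. For every bounded open $U$ and $\varepsilon>0$ there is a Lipschitz function $v$, vanishing outside $U$, such that $|v|\le\varepsilon$ and, almost everywhere in $U$,
\[
A_p(\nabla v+E)-A_p(\nabla v)=\sigma,\qquad|\nabla v|,\,|\nabla v+E|\in[R/a,\,2R].
\]
\end{lemma}

\begin{proof}
Let $b=E/|E|$, and let $b_1,\dots,b_{n-1}$ be an orthonormal basis of $b^\perp$. The monotone function $(p-1)t^{p-2}$ equals $R^{p-2}$ at $t=2R/a$. By the intermediate value theorem, its mean over $(y,y+|E|)$ equals $R^{p-2}$ for some $y\in[2R/a-|E|,\,2R/a]$. In other words,
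\[
(y+|E|)^{p-1}-y^{p-1}=R^{p-2}|E| .
\]
Let $\Xi$ be the set of the $2n$ vectors
\[
yb,\qquad-(y+|E|)b,\qquad-\tfrac12E\pm\big(R^2-\tfrac14|E|^2\big)^{1/2}b_l\quad(1\le l\le n-1).
\]
Every $\xi\in\Xi$ satisfies $A_p(\xi+E)-A_p(\xi)=\sigma$. For the first two vectors this is the choice of $y$, and for the others $|\xi|=|\xi+E|=R$. In all cases $|\xi|,|\xi+E|\in[R/a,2R]$.

For each $x\ne0$ some $\xi\in\Xi$ has $\xi\cdot x<0$: use one of the first two vectors if $b\cdot x\neq0$, and one of the others if $b\cdot x=0$. Hence $\pi(x)=(1+\min_{\xi\in\Xi}\xi\cdot x)_+$ is supported on a bounded convex polytope, in which $\nabla\pi\in\Xi$ almost everywhere. We take $v=\pi_U$, formed as in the proof of Lemma~\ref{lem:lam}.
\end{proof}

Now let $(K_j)_{j\ge0}$ be a sequence with
\begin{equation}\label{eq:K}
2^{p+3}\le K_j\le K_{j+1}\le2K_j,
\end{equation}
and define
\[
(X_j,Y_j)=\begin{cases}\big(2^j,\ a^{p-2}K_j2^{j(p-1)}\big)&\text{if }p>2,\\[2pt]\big(K_j2^j,\ a^{p-2}2^{j(p-1)}\big)&\text{if }p<2.\end{cases}
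\]
In both cases $X_j<X_{j+1}$, $Y_j<Y_{j+1}\le2^pY_j$ and $X_jY_j=a^{p-2}K_j2^{jp}$. For a unit vector $b$ write $[x,y]_b=(xb,yb)$, so that $[-x,-y]_b=[x,y]_{-b}$. We call the states
\begin{equation}\label{eq:term}
[X_j/K_j,\,Y_j]_b,\qquad[X_j,\,Y_j]_b,\qquad[X_j,\,Y_j/K_j]_b\qquad(|b|=1)
\end{equation}
\emph{terminal of level $j$}.

\begin{lemma}\label{lem:step}
Every terminal state of level $j$ is realizable, with a radius between $a2^j$ and $a2^jK_j^{m/p}$. For either sign, $[X_j,\pm Y_j]_b$ has a laminate consisting of two terminal states, of levels $j$ and $j+1$, and of $[X_{j+1},\pm Y_{j+1}]_b$. The weight $\tau_j^\pm$ of the last state satisfies
\begin{equation}\label{eq:tau}
\tau_j^-\le\Big(1+\frac{2^p}{K_j}\Big)^2\frac{K_j}{2^pK_{j+1}}\le\frac34,\qquad
\tau_j^+\ge\Big(1-\frac{2^p}{K_j}\Big)^2\frac{K_j}{2^pK_{j+1}} .
\end{equation}
\end{lemma}

\begin{proof}
For the three states in \eqref{eq:term} we have $\sigma=R^{p-2}E$ with $R=a2^jK_j^{i/|p-2|}$. Here $i=2,1,0$ respectively if $p>2$, and $i=0,1,2$ if $p<2$. The condition $|E|\le R/a$ is clear for $p>2$. For $p<2$ it follows from $1/(2-p)>1$.

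Split $[X_j,\pm Y_j]_b$ into $[\pm X_j/K_j,\pm Y_j]_b$ and $[X_{j+1},\pm Y_j]_b$. Then split the latter into $[X_{j+1},Y_{j+1}/K_{j+1}]_b$ and $[X_{j+1},\pm Y_{j+1}]_b$. Each splitting changes only one component, so the orthogonality condition holds. The resulting weight is
\[
\tau_j^\pm=\frac{X_j\mp X_j/K_j}{X_{j+1}\mp X_j/K_j}\cdot\frac{Y_j\mp Y_{j+1}/K_{j+1}}{Y_{j+1}\mp Y_{j+1}/K_{j+1}} .
\]
Now \eqref{eq:tau} follows from $Y_{j+1}/K_{j+1}\le2^pY_j/K_j$ and the formula for $X_jY_j$.
\end{proof}

\begin{lemma}\label{lem:pair}
Suppose that \eqref{O} fails, and let $B$ be the unit ball. There are continuous functions $u\ne v$ on $\R^n$, vanishing outside $B$, with the following properties. They belong to $W^{1,q}_0(B)$ for all $q\in[1,p)$, their gradients lie in the class $\Lw$ on $B$, and $A_p(\nabla u)-A_p(\nabla v)$ is divergence free in $\R^n$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of $K_j$.} The numbers $f_j=\omega(2^j)^{1/m}+(j+1)^{-2}\le2$ are nonincreasing and summable. Put $g_j=\max_{i\le j}2^{i-j}f_i$. Then $f_j\le g_j\le2$, $g_j/2\le g_{j+1}\le g_j$ and $\sum g_j\le2\sum f_j$. Hence $K_j=2^{p+4}/g_j$ satisfies \eqref{eq:K}, and
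\begin{equation}\label{eq:K2}
\sum_jK_j^{-1}<\infty,\qquad K_j\le C(j+1)^2,\qquad K_j^m\,\omega(2^j)\le C .
\end{equation}
By \eqref{eq:tau} and \eqref{eq:K2},
\[
V_j:=\sum_{k\ge j}2^{(k+1)p}\prod_{i=j}^{k-1}\tau_i^-\le CK_j2^{jp}\sum_{k\ge j}K_k^{-1}<\infty .
\]
Moreover, $V_j=2^{(j+1)p}+\tau_j^-V_{j+1}$.

\emph{Step 2: a cost function.} We assign an index $j$ and a cost $V(z)$ to every state $z=(E,\sigma)$.
\begin{itemize}
\item If $z$ is terminal, $j$ is its smallest level and $V(z)=2^{jp}$.
\item If $z=[X_j,-Y_j]_b$, then $V(z)=V_j$.
\item Otherwise, $j$ is the smallest index with $2(|E|+|\sigma|)\le\min\{X_j,Y_j\}$, and $V(z)=V_j$.
\end{itemize}
Since $X_j/K_j$ and $Y_j$ tend to infinity, $V$ is bounded on bounded sets. In all cases $|E|\le X_j$, $|\sigma|\le Y_j$ and $V(z)\ge2^{jp}$. As $K_j$ grows at most polynomially,
\begin{equation}\label{eq:coer}
|E|^q+|\sigma|^{q/(p-1)}\le C_qV(z)\qquad\text{for }0<q<p .
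\end{equation}

We claim that every nonterminal $z$ has a laminate with $\sum\tau_iV(z_i)\le V(z)$ in which the terminal states have total weight at least $1/8$. For $z=[X_j,-Y_j]_b$ this follows from Lemma~\ref{lem:step} and the recursion for $V_j$.

In the remaining case put $E_\pm=(E\pm\sigma)/2$ and $\ell=|E_+|+|E_-|\le|E|+|\sigma|$. If both $E_\pm$ are nonzero, let $b_\pm=E_\pm/|E_\pm|$. Then
\[
z=\frac{|E_+|}{\ell}\,[\ell,\ell]_{b_+}+\frac{|E_-|}{\ell}\,[\ell,-\ell]_{b_-},
\]
and this is a splitting because $(b_+-b_-)\cdot(b_++b_-)=0$. If one of $E_\pm$ vanishes, $z$ already has the form $[\ell,\pm\ell]_b$. We now split the first component of each such state into $\pm X_jb$, and then the second into $\pm Y_jb$. Since $2\ell\le\min\{X_j,Y_j\}$, each of the four resulting states has conditional weight at least $1/16$. Two of them are terminal of level $j$, and the other two are $[X_j,-Y_j]_{\pm b}$. All four cost at most $V_j$, which proves the claim.

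\emph{Step 3: iteration.} We construct fields $z^k=(\nabla w_k,\sigma_k)$, each a perturbation of the zero state on $B$, starting from $z^0=0$. For each of the finitely many nonterminal values $z$ of $z^k$, apply Lemma~\ref{lem:lam} to the laminate of Step 2, on the open set where $z^k$ is locally equal to $z$. If $\varepsilon$ is small enough, the resulting field $z^{k+1}$ satisfies
\[
\int_BV(z^{k+1})\,dx\le\int_BV(z^k)\,dx+2^{-k},\qquad\|w_{k+1}-w_k\|_\infty\le2^{-k},
\]
by \eqref{eq:lamV}, and the measure of the set of nonterminal points is multiplied by at most $15/16$.

Terminal values are never changed. So $B$ is, up to a null set, a countable disjoint union of open sets $U_i$, on each of which $z^k$ is eventually equal to a terminal state $(E^{(i)},\sigma^{(i)})$. Let $j_i$ be the index of this state. Fatou's lemma gives
\begin{equation}\label{eq:sum}
\sum_i2^{j_ip}|U_i|<\infty .
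\end{equation}
By \eqref{eq:coer} and Vitali's convergence theorem, $w_k$ converges in $W^{1,q}_0(B)$ for every $q\in[1,p)$, and $\sigma_k$ converges in $L^1(\R^n)$. The limit $w$ is continuous and the limit $\sigma$ is divergence free in $\R^n$. On $U_i$ we have $(\nabla w,\sigma)=(E^{(i)},\sigma^{(i)})$. In particular $\nabla w\neq0$ almost everywhere in $B$.

\emph{Step 4: the two functions.} Let $v_i$ be given by Lemma~\ref{lem:real} on $U_i$, with $|v_i|\le2^{-i}$. Write $j=j_i$. By Lemma~\ref{lem:step}, both $t=|\nabla v_i|$ and $t=|\nabla v_i+E^{(i)}|$ lie in $[2^j,\,2a2^jK_j^{m/p}]$ almost everywhere in $U_i$. Hence \eqref{eq:K2} gives
\[
t^p\omega(t)\le C2^{jp}K_j^m\omega(2^j)\le C2^{jp},\qquad t^q\le C_q2^{jp}\quad(0<q<p).
\]
By \eqref{eq:sum}, the series $v=\sum_iv_i$ converges in every $W^{1,q}_0(B)$ with $q<p$; it also converges uniformly. For the same reason $v$ and $u=v+w$ have their gradients in $\Lw$. Finally, $A_p(\nabla u)-A_p(\nabla v)=\sigma$ almost everywhere.
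\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:good}]
We may assume that $E\neq0$. Let $T=T_E$ and $\varepsilon=1/(2\log\lambda)$, and take $\chi$ from Lemma~\ref{lem:cut}. In integrals with respect to $x$, the functions $\chi$ and $\chi'$ are evaluated at $\log T(x)$. Constants may depend on $\mathcal B$, but only those denoted by $C_\lambda$ depend on $\lambda$. Put
\[
I=\int_\Omega\Phi\,\chi^m\,dx,\qquad J=\int_\Omega|\sigma|\,T\chi^{m-1}|\chi'|\,dx .
\]
Let $\psi(t)=\chi(\log t)^m$. By Lemma~\ref{lem:cut}(b), the functions $t^\beta\psi(t)$ and $t^{1+\beta}|\psi'(t)|$ are nondecreasing and bounded. Therefore
\[
\int_0^Tt|\psi'(t)|\,dt\le2mT\chi^{m-1}|\chi'|,\qquad\int_0^T\psi(t)\,dt\le C_\lambda T^{1-\beta}.
\]
Since $\|T\|_{L^{q_0}}\le C$, estimate \eqref{eq:int} and H\"older's inequality give
\begin{equation}\label{eq:IJ}
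I\le CJ+C_\lambda\|D\|_{L^{q_0/(p-1)}} .
\end{equation}
Also $J\le C_\lambda\int_\Omega H^{p-1}T^{1-\beta}dx<\infty$, so $I$ is finite.

Split $\Omega$ into $\Omega_1=\{H\le T^2\}$ and $\Omega_2=\{H>T^2\}$. On $\Omega_1$, Lemma~\ref{lem:cut}(c) gives
\[
H^p|\chi'|^m\le C\varepsilon^mH^p\big(\omega(T^2)+T^{-\beta/2}\big)\le C\varepsilon^m\big(H^p\omega(H)+H^{p-\beta/4}\big).
\]
At each point $H$ equals $|\nabla u|$ or $|\nabla v|$, and so
\begin{equation}\label{eq:O1}
\int_{\Omega_1}H^p|\chi'|^m\,dx\le C\varepsilon^m .
\end{equation}
We claim that
\begin{equation}\label{eq:J}
J\le C\varepsilon\,\big(I^{1-1/m}+1\big).
\end{equation}

\emph{The case $p>2$.} Here $\frac12+\frac1p+\frac1m=1$. Lemma~\ref{lem:max} with $\rho=\psi$, together with \eqref{p>2}, gives $\int_\Omega T^p\chi^m\,dx\le CI$. By \eqref{p>2}, H\"older's inequality and \eqref{eq:O1}, the contribution of $\Omega_1$ to $J$ is at most
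\[
C\int_{\Omega_1}(\Phi\chi^m)^{1/2}(T^p\chi^m)^{1/p}(H^p|\chi'|^m)^{1/m}dx\le C\varepsilon I^{1-1/m}.
\]
On $\Omega_2$ the integrand of $J$ is at most $C\varepsilon H^{p-1/2}$, whose integral is at most $C\varepsilon$. This proves \eqref{eq:J}.

\emph{The case $p<2$.} Here $\frac12+\frac1m=\frac1p$, and hence $m-p=mp/2$. The function
\[
\rho(t)=\chi(\log t)^{m-p}|\chi'(\log t)|^p
\]
satisfies the assumptions of Lemma~\ref{lem:max}, by Lemma~\ref{lem:cut}(b). From \eqref{p<2} and H\"older's inequality we get
\[
J\le CI^{1/p'}\Big(\int_\Omega T^p\rho(T)\,dx\Big)^{1/p}\le CI^{1/p'}\Big(\int_\Omega|E|^p\rho(T)\,dx\Big)^{1/p}.
\]
By \eqref{p<2}, H\"older's inequality and \eqref{eq:O1},
\[
\int_{\Omega_1}|E|^p\rho(T)\,dx=\int_{\Omega_1}(\Phi\chi^m)^{p/2}(H^p|\chi'|^m)^{p/m}dx\le C\varepsilon^pI^{p/2}.
\]
On $\Omega_2$ we have $|E|\le T<H^{1/2}$, so $|E|^p\rho(T)\le\varepsilon^pH^{p/2}$. Thus $J\le C\varepsilon I^{1/p'}(I^{1/2}+1)$. Since $\frac1{p'}+\frac12=1-\frac1m$, this proves \eqref{eq:J}.

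Combining \eqref{eq:IJ} and \eqref{eq:J} with Young's inequality, we obtain $I\le C\varepsilon+C_\lambda\|D\|_{L^{q_0/(p-1)}}$. By Lemma~\ref{lem:cut}(a), $\chi(\log T)\ge1-\varepsilon\log\lambda=1/2$ on $\{T\le\lambda\}$, and \eqref{eq:good} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
For (i), let $\lambda\to\infty$ in \eqref{eq:good} with $D=0$. This gives $\Phi=0$ almost everywhere, so $u=v$.

The function $\hat\omega(t)=\omega(t^2)$ also satisfies \eqref{O}. By Lemma~\ref{lem:global}, every solution in $W_0^{1,q_0}(\Omega)$ with datum in $\Lw$ has its gradient in $\mathcal L_{\hat\omega}$. The uniqueness in (ii) thus follows from (i).

Now let $F_k$ be bounded in $\Lw$ and converge to $F$ in $L^{q_0}$, and suppose that $u_k\in W_0^{1,q_0}(\Omega)$ are corresponding solutions. Their gradients are bounded in $\mathcal L_{\hat\omega}$. Apply Theorem~\ref{th:good}, with $\hat\omega$, to the pairs $(u_k,u_l)$ and $D=A_p(F_k)-A_p(F_l)$. Writing $T=T_{\nabla u_k-\nabla u_l}$, we get
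\[
\limsup_{k,l\to\infty}\int_{\{T\le\lambda\}}\Phi(\nabla u_k,\nabla u_l)\,dx\le\frac C{\log\lambda},\qquad|\{T>\lambda\}|\le C\lambda^{-q_0}.
\]
Hence $\Phi(\nabla u_k,\nabla u_l)\to0$ in measure. By Lemma~\ref{lem:point}, $\nabla u_k$ is a Cauchy sequence in $L^q$ for every $q<p$, and the limit of $u_k$ solves \eqref{eq:main} with datum $F$. Taking $F_k=F\mathbf 1_{\{|F|\le k\}}$ and the energy solutions $u_k$ proves the existence in (ii). The same argument, combined with uniqueness, proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:non}]
Choose disjoint balls $B_{\varrho_i}(x_i)\subset\Omega$, $i\in\mathbb N$. With $u,v$ from Lemma~\ref{lem:pair}, put $u^{(i)}(x)=\varrho_iu((x-x_i)/\varrho_i)$ and define $v^{(i)}$ in the same way. For $S\subset\mathbb N$ let
\[
v_S=\sum_{i\in S}u^{(i)}+\sum_{i\notin S}v^{(i)} .
\]
The rescaling preserves the values of the gradients, and $\varrho_i\to0$. Hence the series converge uniformly and in $W^{1,q}_0(\Omega)$ for all $q<p$, and $\nabla v_S\in\Lw$. The functions $v_S$ are pairwise distinct, and
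\begin{equation}\label{eq:sigmaS}
\sigma_S:=A_p(\nabla v_S)-A_p(\nabla v_\emptyset)\quad\text{is divergence free in }\R^n .
\end{equation}
Therefore all $v_S$ solve \eqref{eq:pLap} with $F=\nabla v_\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first space is $\Lw$ with $\omega(t)=\log^{-\theta}(e+t)$, and \eqref{O} holds exactly when $\theta\le m$. So Theorems~\ref{th:unique} and~\ref{th:non} apply. The first space is contained in the second, because $\varepsilon^\theta t^{-\varepsilon}\le C\log^{-\theta}t$ for $t\ge e$. This gives nonuniqueness in the second space when $\theta>m$.

Let $\theta\le m$, and let $F$ belong to the second space. Take $\omega(t)=(\log t\,\log\log t)^{-m}$ for large $t$, extended by a constant. It satisfies \eqref{O}. On the set where $2^k<\log|F|\le2^{k+1}$ we have $|F|^p\le e^2|F|^{p-\varepsilon}$ with $\varepsilon=2^{-k}$. For large $k$, this set contributes at most $C2^{k\theta}(k2^k)^{-m}\le Ck^{-m}$ to $\int|F|^p\omega(|F|)$. Hence $F\in\Lw$, and Theorem~\ref{th:unique} applies.
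\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Leb}]
(i) It suffices to approximate a given $F_0\in L^p$. Let $u_0=\Hp F_0$. The field $\zeta=A_p(F_0)-A_p(\nabla u_0)\in L^{p'}$ is divergence free in $\Omega$. Choose $u_1\in C_c^\infty(\Omega)$ close to $u_0$ in $W^{1,p}$. Let $v_S$ be the functions from the proof of Theorem~\ref{th:non}, constructed in $\Omega\setminus\operatorname{supp}u_1$ with $\omega(t)=(1+t)^{-1}$. For $\kappa>0$ define $F$ by
\[
A_p(F)=A_p(\nabla u_1+\kappa\nabla v_\emptyset)+\zeta .
\]
By choosing first $u_1$ and then $\kappa$, we make $F$ as close to $F_0$ in $L^q$ as we wish. The functions $u_S=u_1+\kappa v_S$ satisfy
\[
A_p(F)=A_p(\nabla u_S)+\zeta-\kappa^{p-1}\sigma_S ,
\]
so by \eqref{eq:sigmaS} they all solve \eqref{eq:pLap}. Fix $S$, let $u^k\in C_c^\infty(\Omega)$ converge to $u_S$ in $W^{1,q}$, and let $\sigma^k$ be mollifications of $\sigma_S$. Define $F_k$ by $A_p(F_k)=A_p(\nabla u^k)+\zeta-\kappa^{p-1}\sigma^k$. Then $F_k\in L^p$, $\Hp F_k=u^k$, and $F_k\to F$ in $L^q$.

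(ii) Let $G_k$ be the union of all open sets $G\subset L^q$ such that the set of all solutions in $W^{1,q_0}_0(\Omega)$ with data in $G$ has diameter less than $1/k$ in that space. By Lemma~\ref{lem:energy}, the open set $G_k$ contains $L^p$. Hence $\bigcap_kG_k$ is a dense $G_\delta$ set. A datum $F$ in this set has at most one solution. If $F_l\in L^p$ converge to $F$ in $L^q$, their energy solutions form a Cauchy sequence in $W_0^{1,q_0}(\Omega)$, and the limit is a solution with datum $F$.

(iii) Since $\Hp(tF)=t\Hp F$ for $t>0$, uniform continuity on the unit ball is equivalent to uniform continuity on all bounded sets. The case $q=p$ is classical: testing with the difference of two solutions gives $\int_\Omega\Phi\le C\|D\|_{L^{p'}}\|E\|_{L^p}$, and one concludes by \eqref{p>2}, or by \eqref{p<2} and H\"older's inequality. For $q<p$, uniform continuity fails by (i).

Let $q>p$. In Lemma~\ref{lem:step} take $K_j=K$ constant. Then $\tau=\tau_j^+$ does not depend on $j$, and by \eqref{eq:tau} we can fix $K$ so large that $2^q\tau>1$. Put $L_N=2^N\tau^{N/q}$, so that $L_N\to\infty$. Applying Lemma~\ref{lem:step} $N$ times with the positive sign gives a laminate $(\tau_i,z_i)$ of $[X_0,Y_0]_b$ in which all states are terminal. The state $[X_N,Y_N]_b$ has weight $\tau^N$, and the radii satisfy
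\[
\sum_i\tau_iR_i^q\le C\sum_{j=0}^N\tau^j2^{jq}\le CL_N^q .
\]

Fix a ball $U\Subset\Omega$ and $w_0\in C_c^\infty(\Omega)$ with $\nabla w_0=X_0b$ on $U$. Apply Lemma~\ref{lem:lam} on $U$, and set $w=w_0+\varphi$ and $\sigma=Y_0b+\zeta$. Let $v$ be given by Lemma~\ref{lem:real} on each $U_i$ and be zero elsewhere. Put $u=v+w$ and $F=\nabla v$, and define $F'$ by $A_p(F')=A_p(\nabla u)-\sigma$. Both data are bounded, and $\Hp F=v$, $\Hp F'=u$.

We have $F'=F$ on $\bigcup_iU_i$, and $F=0$ almost everywhere on its complement. Outside $U$, the field $F'$ does not depend on $N$. The set $U\setminus\bigcup_iU_i$ has measure at most $\varepsilon|U|$, and there $F'$ is bounded independently of $\varepsilon$. Also $(1-\varepsilon)\tau_i|U|\le|U_i|\le(\tau_i+\varepsilon)|U|$. If $\varepsilon$ is small enough, depending on $N$, we obtain
\[
\|F-F'\|_{L^q}\le C,\qquad\|F\|_{L^q}\le CL_N,\qquad\|\nabla u-\nabla v\|_{L^q}\ge cL_N,
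\]
with constants independent of $N$. Dividing the data by $L_N$ and letting $N\to\infty$ shows that uniform continuity fails.
\end{proof}

\end{document}
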